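\documentclass[a4paper]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\vol}{vol}
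\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

\title[Polydisc Quotients and a Dimension-Free Fujita Theorem]
{Pluricanonical Systems of Polydisc Quotients and a Dimension-Free Fujita Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14C20, 14E25. Secondary: 14F18, 32N10, 11F41.}
\keywords{Pluricanonical maps, Fujita's conjecture, numerical dimension, polydisc
quotients, varieties isogenous to a product, Hilbert modular forms}

\begin{abstract}
We prove a freeness theorem for adjoint systems in which the dimension of the variety
does not appear. If $L_1,\dots,L_s$ are nef line bundles with ample sum on a smooth
projective variety $X$, then
\[
K_X+m_1L_1+\dots+m_sL_s
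\]
is base-point free as soon as each $m_i$ is at least $\ee=2.718\ldots$ times the numerical
dimension of $L_i$. The bundles $L_i$ need not be semiample.

\noindent
As a consequence, on every smooth compact quotient of a polydisc of unmixed type, in any
dimension, $4K_X$ is base-point free and $8K_X$ is very ample. Likewise, over every totally
real field and at every neat level, the Hilbert cusp forms of weight $5$ have no common
zero and those of weight $10$ embed the Hilbert modular variety.
\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about a variety with ample canonical bundle is to find the multiples
$mK_X$ that are base-point free or very ample. For a curve, $3K_X$ is always very ample.
For a surface the same holds for $5K_X$, by Bombieri \cite{Bom73}. In dimension $n$,
Fujita conjectured that $K_X+mL$ is base-point free for $L$ ample and $m\geq n+1$.
Angehrn--Siu \cite{AS95} proved a quadratic bound, Han \cite{Han26} a linear one, and a
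proof of the conjecture itself is given in the recent preprint \cite{OAI26}. It yields the
freeness of $mK_X$ for $m\geq n+2$ and, by Castelnuovo--Mumford regularity, a bound for
very ampleness which is quadratic in $n$. Some growth with $n$ is unavoidable: on a double
cover of $\PP^n$ branched in degree $2n+4$, the system $|mK_X|$ is not birational for
$m\leq n+1$.

Much better behaviour is expected of \emph{varieties isogenous to a product}, the free
quotients $(C_1\times\dots\times C_n)/G$ of products of curves of genus at least $2$
introduced by Catanese \cite{Cat00}. Alessandro, Frapporti and Glei\ss ner \cite{AFG25}
showed that the $4$-canonical map of such a threefold is birational if $p_g\geq5$. They also
found that $2K_X$ is free and $3K_X$ is birational in all the $347$ families which they
tabulated, and asked whether this is so for every regular unmixed threefold of this kind.
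Their argument for the $4$-canonical map rests on the universal cover being a polydisc. One
is thus led to ask whether polydisc quotients obey pluricanonical bounds which are
\emph{independent of the dimension}.

The difficult quotients are the irreducible ones, such as quaternionic Shimura varieties.
No finite \'etale cover of them is a product, so there are no curves to reduce to. The
effective results for locally symmetric varieties of Hwang--To \cite{HT00}, Yeung
\cite{Yeu00} and Wu \cite{Wu15} give small multiples when the injectivity radius or the
Seshadri constant is large, for instance on deep covers, but not on a given quotient.

What does survive of the product structure is a decomposition $K_X=K_1+\dots+K_n$ into nef
line bundles with $K_i^2\equiv0$. For an irreducible quotient with $n\geq 2$ no positive
multiple of $K_i$ has a section. Our main result shows that such purely numerical
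information is enough: in Fujita's bound, the dimension can be replaced by the numerical
dimensions $\nu(L_i)$ of the summands of the polarization. We write $\ee$ for Euler's number
and $\mathbf B_+$ for the augmented base locus, which is empty for an ample bundle.

\begin{letterthm}[Theorem \ref{main}]\label{thmA}
Let $X$ be a smooth complex projective variety, let $L_1,\dots,L_s$ be nef line bundles and
let $m_1,\dots,m_s$ be positive integers such that $M:=\sum m_iL_i$ is big. Suppose that
each index $i$ satisfies at least one of the following conditions:
\begin{itemize}
\item[$(a)$] $m_i\geq \ee\cdot\nu(L_i)$;
\item[$(b)$] $m_i\geq\nu(L_i)+2$, and $L_i$ is the pullback of an ample line bundle under a
morphism to a projective variety.
\end{itemize}
Then $K_X+M$ has no base point outside $\mathbf B_+(M)$.
\end{letterthm}

On a product of projective spaces one needs $m_i\geq\nu(L_i)+1$. So $(a)$ is optimal up to
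the constant factor, and $(b)$ up to one unit. For the canonical bundle we obtain a bound
in terms of holonomy.

\begin{letterthm}[Theorem \ref{holonomy}]\label{thmB}
Let $X$ be a smooth projective variety with $K_X$ ample. Let $\nu$ be the largest dimension
of an irreducible summand of the holonomy representation of its K\"ahler--Einstein metric on
the holomorphic tangent space, and put $m_0:=1+\lceil\ee\nu\rceil$. Then $mK_X$ is
base-point free for $m\geq m_0$. If the universal cover of $X$ is a bounded domain, then
$mK_X$ is very ample for $m\geq2m_0$.
\end{letterthm}

Let $\HH$ be the upper half-plane. A quotient $\Gamma\backslash\HH^n$ is of \emph{unmixed
type} if $\Gamma\subset\PSL_2(\RR)^n$. Then $\nu=1$, and we get a positive answer to the
question on the dimension raised above.

\begin{letterthm}[Corollary \ref{polydisc}]\label{thmC}
Let $X=\Gamma\backslash\HH^n$, where $n$ is arbitrary and $\Gamma\subset\PSL_2(\RR)^n$ is a
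torsion-free cocompact lattice. Then $mK_X$ is base-point free for $m\geq4$ and very ample
for $m\geq8$. If $\Gamma$ lifts to $\SL_2(\RR)^n$, these bounds improve to $3$ and $5$.
\end{letterthm}

Theorem \ref{thmA} allows $M$ to be only nef and big, so it applies to non-compact
quotients as well.

\begin{letterthm}[Theorem \ref{hilbert}]\label{thmD}
Let $F$ be a totally real field of degree $n\geq2$ and let $\Gamma\subset\SL_2(F)$ be a neat
arithmetic subgroup. The cusp forms for $\Gamma$ of weight $(\kappa_1,\dots,\kappa_n)$ have
no common zero in $\HH^n$ if all $\kappa_i\geq5$. They separate the points and the tangent
vectors of $\Gamma\backslash\HH^n$ if all $\kappa_i\geq10$.
\end{letterthm}

The constants in Theorem \ref{thmC} cannot be lowered below $2$ and $3$, as one sees from
surfaces isogenous to a product with $p_g=0$ and from products of genus-$2$ curves. We do not
reach these values, and so we do not settle the exact questions of \cite{AFG25} on threefolds.
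For quotients of mixed type our bound depends on how $\Gamma$ permutes the factors, see
Remark \ref{mixed}.

\medskip

The outline of the proof of Theorem \ref{thmA} is taken from \cite{OAI26}. One minimizes an
exponential average of vanishing orders over all valuations through a given point. One then
excludes positive-dimensional centres by a tangential variation and the Brunn--Minkowski
inequality, after moving to a general point as in \cite{AS95}. The functional is a local
variant of the $\mathbf H$-invariant studied by Han--Li \cite{HL24}. The dimension enters this
argument through the rate at which the average grows with the polarization. Our new
ingredient is Proposition \ref{growth}: in the direction of a nef class $N$, and for every
valuation, the order of growth is at most $\nu(N)$. This lets us vary the polarization in a
direction chosen according to the centre. The estimate is asymptotic, whereas \cite{OAI26}
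works in a fixed degree. We therefore construct asymptotic minimizers, using uniform
approximation in the style of Blum--Jonsson \cite{BJ20} and a theorem of Xu \cite{Xu20}. No
result of \cite{OAI26} is used in the proofs.

\medskip

In Section \ref{sec1} we set up valuations and Okounkov bodies. Section \ref{sec2} contains
the growth estimate. In Section \ref{sec3} we construct minimizers, and in Section \ref{sec4}
we show that their centres are points and prove Theorem \ref{thmA}. Section \ref{sec5} passes
from freeness to embeddings by means of Poincar\'e series and contains the proofs of Theorems
\ref{thmB}, \ref{thmC} and \ref{thmD}.

\section{Valuations and Okounkov Bodies}\label{sec1}

In Sections \ref{sec1}--\ref{sec4}, $X$ is a smooth complex projective variety of dimension
$n\geq1$. The \emph{numerical dimension} $\nu(N)$ of a nef $\QQ$-divisor $N$ is the largest
$q$ with $N^q\cdot H^{n-q}\neq0$, where $H$ is ample. For multiplier ideals we refer to
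\cite{Laz04}.

\subsection{Valuations}
By a \emph{valuation} we always mean a quasi-monomial one, see \cite{JM12}. It is given by a
birational morphism $\pi\colon Y\to X$ with $Y$ smooth and projective, a simple normal crossing
divisor $E$ containing the exceptional locus, components $E_1,\dots,E_r$ of $E$, a component
$W$ of their intersection, and weights $w\in\RR_{>0}^r$. The valuation $v$ is monomial along
$W$ with weight $w_i$ on $E_i$. Its \emph{centre} is the closed subvariety $\pi(W)$, and its
\emph{log discrepancy} is
\[
A(v):=\sum_i w_i\,(1+\ord_{E_i}K_{Y/X}).
\]
We allow $r=0$. This gives the trivial valuation $0$, with centre $X$ and $A(0)=0$.

We shall use three facts. Here $B$ is an effective $\QQ$-divisor, $\bb_\bullet$ is a non-zero
graded sequence of ideals, and $v(\bb_\bullet):=\inf_j v(\bb_j)/j$.
\begin{itemize}
\item[(V1)] If the centre of $v$ contains $x$, then
$v(B)\leq A(v)/\lct_x(B)\leq A(v)\mult_xB$.
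\item[(V2)] $v(\JJ(\bb_\bullet^t))\geq t\,v(\bb_\bullet)-A(v)$ for all $t>0$.
\item[(V3)] If $\JJ(\bb_\bullet)$ vanishes along a subvariety $Z$, then there is a non-trivial
valuation $v$ whose centre contains $Z$ and which satisfies $v(\bb_\bullet)\geq A(v)$.
\end{itemize}
The first two are standard. The third is Xu's theorem that the log canonical threshold of a
graded sequence is computed by a quasi-monomial valuation \cite[Theorem 1.1]{Xu20}, applied to
the germ $\operatorname{Spec}\mathcal O_{X,Z}$; see also \cite[Section 7]{JM12}.

\begin{definition}
For a valuation $v$, a nef and big $\QQ$-divisor $D$ and $\lambda>0$, we put
\[
c_v(D;\lambda):=\lim_j\frac{n!}{j^n}\dim\frac{H^0(X,jD)}{\{\sigma\mid v(\sigma)\geq j\lambda\}},
\qquad
P(v;D):=\int_0^\infty\ee^{-\lambda}\,c_v(D;\lambda)\,d\lambda .
\]
The limit runs over the $j$ for which $jD$ is integral. It exists by \eqref{integral} below.
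\end{definition}

\subsection{Okounkov Bodies Adapted to a Valuation}\label{bodies}
Let $v$ be as above, with centre $Z$. Let $f\colon X\to T$ be a morphism to a projective
variety, for instance the identity, and put $k:=\dim f(Z)$. Choose a point $p\in W$ lying on no
component of $E$ other than $E_1,\dots,E_r$, such that $f(Z)$ is smooth at $f\pi(p)$ and
$W\to f(Z)$ is smooth at $p$. Such points form a dense open subset of $W$. We take local
coordinates
\[
y_1,\dots,y_r,\qquad u_1,\dots,u_k,\qquad z_1,\dots,z_{n-r-k}
\]
on $Y$ at $p$, where $E_i=\{y_i=0\}$ and the $u_i$ are pulled back from functions on $T$ which
restrict to local coordinates on $f(Z)$.

Order the monomials $y^\alpha u^\beta z^\gamma$ first by $w\cdot\alpha$, then by
$|\beta|:=\sum\beta_i$, and then lexicographically. For a non-zero section $\sigma$ of a line
bundle on $X$, let $\init(\sigma)=(\alpha,\beta,\gamma)$ be the least exponent in the Taylor
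series of $\pi^*\sigma$. Then $v(\sigma)=w\cdot\alpha$, the map $\init$ is additive on products,
and the number of its values on a linear space of sections is the dimension of that space.

We recall the equidistribution theorem of Okounkov and Khovanskii \cite{KK12,Bou14}. Suppose
that a graded semigroup $S\subset\NN\times\NN^n$ generates the group $\ZZ^{n+1}$ and that
$\#S_j=O(j^n)$. Then the closure of $\bigcup_{j\geq1}S_j/j$ is a convex body, and $j^{-n}$ times
the counting measure on $S_j/j$ converges to the Lebesgue measure on this body. This applies to
the initial exponents of the sections of a big line bundle. After rescaling we obtain, for every
nef and big $\QQ$-divisor $D$, a convex body $\Delta(D)\subset\RR^n_{\geq0}$ of volume $D^n/n!$
with
\begin{equation}\label{integral}
c_v(D;\lambda)=n!\,\vol\big(\Delta(D)\cap\{w\cdot\alpha<\lambda\}\big),
\qquad
P(v;D)=n!\int_{\Delta(D)}\ee^{-w\cdot\alpha}.
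\end{equation}

\begin{remark}\label{continuity}
Let $H$ be semiample. Multiplication by a section not vanishing at $\pi(p)$ shows that the
bodies $\Delta(D+\varepsilon H)$ decrease as $\varepsilon\downarrow0$ and contain $\Delta(D)$.
Their volumes tend to that of $\Delta(D)$. Hence their intersection is $\Delta(D)$, and
$P(v;D+\varepsilon H)\to P(v;D)$.
\end{remark}

\begin{lemma}\label{translate}
Let $N$ be a nef line bundle on $T$ and suppose $k\geq1$. There is a compact convex set
$\Lambda\subset\RR^k$ with $k!\vol(\Lambda)=N^k\cdot f(Z)$ such that
\[
\Delta(D)+t\,(0\times\Lambda\times0)\subset\Delta(D+tf^*N)
\]
for every nef and big $\QQ$-divisor $D$ and every rational $t>0$.
\end{lemma}

\begin{proof}
Suppose first that $N$ is ample, and let $\Lambda$ be the Okounkov body of $N|_{f(Z)}$ in the
coordinates $u$. For large $j$, a non-zero section of $jN|_{f(Z)}$ with initial exponent $\beta$
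extends to a section $\sigma$ on $T$. The restriction of $\pi^*f^*\sigma$ to $W$ is a non-zero
series in $u$ alone, so $\init(f^*\sigma)=(0,\beta,0)$. The inclusion follows by multiplying
sections. If $N$ is nef, choose $H$ ample on $T$, intersect the decreasing sets obtained for
$N+\varepsilon H$, and apply Remark \ref{continuity}.
\end{proof}

\section{Growth in a Nef Direction}\label{sec2}

The volume $(D+tN)^n$ is a polynomial in $t$ of degree at most $\nu(N)$ with non-negative
coefficients. We show that the part of the volume cut out by a valuation grows no faster. The
tools are a Stanley decomposition and the weak form of Macaulay's bound on Hilbert functions.

\begin{proposition}\label{growth}
Let $D$ and $N$ be nef $\QQ$-divisors such that $D+N$ is big. For every valuation $v$ and every
rational $t\geq1$,
\[
P(v;D+tN)\leq t^{\nu(N)}\,P(v;D+N).
\]
\end{proposition}

\begin{proof}
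We prove that for ample $\QQ$-divisors $D,N$, any integer $\nu\geq0$ and any $\lambda>0$,
\begin{equation}\label{growth-ample}
c_v(D+tN;\lambda)\leq t^\nu c_v(D+N;\lambda)+\sum_{q>\nu}\binom nq\,t^q\,D^{n-q}\cdot N^q .
\end{equation}
To deduce the proposition, apply this to $D+\varepsilon H$ and $N+\varepsilon H$ with $H$ ample
and $\nu=\nu(N)$, integrate against $\ee^{-\lambda}$, and let $\varepsilon\to0$. The last sum
tends to $0$, and Remark \ref{continuity} takes care of the other two terms.

Since $c_v(lD;l\lambda)=l^nc_v(D;\lambda)$, we may assume that $D$ and $N$ are very ample.
Consider the bigraded polynomial ring whose variables \emph{of the first kind} are a basis of
$H^0(X,D)$ and whose variables \emph{of the second kind} are a basis of $H^0(X,N)$. Its part of
bidegree $(i,j)$ maps to $H^0(X,iD+jN)$, surjectively when $i$ and $j$ are large. Let $I$ be the
kernel, and let $I^\mu\supset I$ be the ideal spanned by the bihomogeneous polynomials whose image
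$\sigma$ satisfies $v(\sigma)\geq\mu$. Fix a monomial order. Denote by $\Sigma$ and
$\Sigma^\mu\subset\Sigma$ the sets of monomials outside the initial ideals of $I$ and $I^\mu$.
Both are closed under taking divisors. For large $i$ and $j$,
\[
\#\Sigma_{i,j}=h^0(X,iD+jN),\qquad
\#\Sigma^\mu_{i,j}=\dim\frac{H^0(X,iD+jN)}{\{\sigma\mid v(\sigma)\geq\mu\}} .
\]

Choose an integer $l_0$ exceeding all exponents in a finite set of monomial generators of the
initial ideal of $I$. Sort the monomials of $\Sigma$ according to their exponent vectors
truncated at $l_0$. This divides $\Sigma$ into finitely many classes, which do not depend on
$\mu$. Each class $C$ consists of one monomial, say of bidegree $(i_0,j_0)$, multiplied by all
monomials in some $q'+1$ variables of the first kind and some $q+1$ variables of the second kind.
Classes with $q'=-1$ or $q=-1$ are empty in large bidegrees and can be ignored. For the others
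\[
\#C_{i,j}=\binom{i-i_0+q'}{q'}\binom{j-j_0+q}{q}.
\]
Comparison with the Riemann--Roch polynomial shows that $q'+q\leq n$, and that exactly
$D^{n-q}\cdot N^q$ classes have type $(q',q)=(n-q,q)$.

\begin{claim}\label{density}
For fixed $C$, $\mu$ and $i\geq i_0$, the ratio $\#(\Sigma^\mu\cap C_{i,j})/\#C_{i,j}$ is
non-increasing in $j\geq j_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{density}]
Divide by the distinguished monomial of $C$, so that $j_0=0$, and put
$h(j):=\#(\Sigma^\mu\cap C_{i,j})$. Let $\xi_0,\dots,\xi_q$ be the variables of the second kind
belonging to $C$. The number $(j+1)h(j+1)$ is the sum of the exponents $\deg_{\xi_l}g$ over all
$l$ and all $g\in\Sigma^\mu\cap C_{i,j+1}$. If such an exponent is positive, then
$g/\xi_l\in\Sigma^\mu\cap C_{i,j}$. Therefore
\[
(j+1)\,h(j+1)\leq\sum_{g'\in\Sigma^\mu\cap C_{i,j}}\ \sum_{l=0}^q(\deg_{\xi_l}g'+1)=(j+q+1)\,h(j).
\]
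Since $(j+1)\,\#C_{i,j+1}=(j+q+1)\,\#C_{i,j}$, the claim follows.
\end{proof}

Now take $\mu=j\lambda$ and compare the bidegrees $(j,j)$ and $(j,tj)$ for $j$ large and
divisible. If $q\leq\nu$, the claim gives
\[
\#(\Sigma^\mu\cap C_{j,tj})\leq(t^\nu+o(1))\,\#(\Sigma^\mu\cap C_{j,j}).
\]
If $q>\nu$, we bound the left-hand side by $\#C_{j,tj}$. Summing over the classes and multiplying
by $n!/j^n$, we obtain \eqref{growth-ample} in the limit.
\end{proof}

\section{Existence of Minimizers}\label{sec3}

Fix a nef and big line bundle $M$, and put $R_j:=H^0(X,jM)$ and
$U:=X\setminus\mathbf B_+(M)$. No point of $U$ is in the stable base locus of $M$, and
$M^{\dim Z}\cdot Z>0$ for every subvariety $Z$ meeting $U$.

\begin{definition}
For a valuation $v$ and a point $x\in U$ we set
\[
\Theta(v):=\ee^{A(v)}P(v;M),\qquad
\theta(x):=\inf\{\Theta(v)\mid\text{the centre of $v$ contains $x$}\}.
\]
A valuation attaining this infimum is called a \emph{minimizer at $x$}.
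\end{definition}

Choose $c_0$ such that $\mult_x\sigma\leq c_0j$ for all $x\in X$ and all non-zero
$\sigma\in R_j$. Suppose that the centre of $v$ meets $U$, and choose $p$ in Subsection
\ref{bodies} over $U$. Then $\Delta(M)$ contains the origin, and $w\cdot\alpha\leq c_0A(v)$ on
$\Delta(M)$ by (V1). Integrating in \eqref{integral} only over $(1+c_0A(v))^{-1}\Delta(M)$, we get
\begin{equation}\label{coercive}
\Theta(v)\geq\frac{\ee^{A(v)-1}\,M^n}{(1+c_0A(v))^n}.
\end{equation}

We take limits of valuations among filtrations. A \emph{filtration} $F$ is a family of subspaces
$F^\lambda R_j\subset R_j$ for $\lambda\geq0$, decreasing in $\lambda$, with $F^0R_j=R_j$ and
$F^\lambda R_j\cdot F^{\lambda'}R_{j'}\subset F^{\lambda+\lambda'}R_{j+j'}$. We put
\[
V_F(\lambda):=\limsup_j\frac{n!}{j^n}\dim F^{j\lambda}R_j,\qquad
P(F):=\int_0^\infty\ee^{-\lambda}\big(M^n-V_F(\lambda)\big)\,d\lambda,
\]
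and we denote by $\bb_\bullet(F,\lambda)$ the graded sequence formed by the base ideals of the
spaces $F^{j\lambda}R_j$. A valuation $v$ defines the filtration
$F_v^\lambda R_j:=\{\sigma\mid v(\sigma)\geq\lambda\}$, and $P(F_v)=P(v;M)$. We abbreviate
$V_{F_v}$ to $V_v$. The next lemma leads back from filtrations to valuations, by a
supporting-line argument familiar from K-stability, cf.~\cite{HL24}.

\begin{lemma}\label{support}
Let $F$ be a filtration and let $a\geq0$.
\begin{enumerate}
\item If $F^{j\lambda}R_j=0$ for all $\lambda>a$ and $j\geq1$, then $\Theta(0)\leq\ee^aP(F)$.
\item Let $v$ be a non-trivial valuation whose centre meets $U$, with
$v(\bb_\bullet(F,a))\geq A(v)$. Then $\Theta(tv)\leq\ee^aP(F)$ for some $t\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have $P(F)\geq\int_a^\infty\ee^{-\lambda}M^n\,d\lambda=\ee^{-a}\Theta(0)$.

For (2), let $C\subset\RR^2$ be the closure of the set of points $(\lambda,v(\sigma)/j)$ with
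$j\geq1$ and $0\neq\sigma\in F^{j\lambda}R_j$. It is convex, because $F$ is multiplicative. It
contains the origin, because the centre of $v$ meets $U$. By hypothesis it misses the open
quadrant $\{(\lambda,\mu)\mid\lambda>a,\ \mu<A(v)\}$. So there are $t,t'\geq0$, not both zero,
such that
\[
t\,(\mu-A(v))\geq t'(\lambda-a)\qquad\text{for all }(\lambda,\mu)\in C.
\]
At the origin this reads $tA(v)\leq t'a$. Thus $t'>0$, and we may take $t'=1$. Put
$\delta:=a-A(tv)\geq0$. Every $\sigma\in F^{j\lambda}R_j$ satisfies
$tv(\sigma)\geq j(\lambda-\delta)$, so $V_F(\lambda)\leq V_{tv}(\lambda-\delta)$ for
$\lambda>\delta$. Integration over $\lambda>\delta$ gives $P(F)\geq\ee^{-\delta}P(tv;M)$, which is
the assertion.
\end{proof}

\begin{proposition}\label{compact}
Let $x_i\to x$ be a sequence converging in $U$ in the Euclidean topology, and let $v_i$ be a
valuation whose centre contains $x_i$. Then there is a valuation $v$ whose centre contains $x$
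such that $\Theta(v)\leq\liminf\Theta(v_i)$. In particular, every point of $U$ has a minimizer,
and $\theta$ is lower semicontinuous on $U$.
\end{proposition}

\begin{proof}
We may assume that $\Theta(v_i)$ has a finite limit. By \eqref{coercive} the numbers $A(v_i)$ are
bounded. After passing to a subsequence, $A(v_i)\to a$ and, by Helly's theorem, the monotone
functions $V_{v_i}$ converge pointwise to a function $V_\infty$. Fix a non-principal ultrafilter
on the set of indices $i$. For each $\lambda$ and $j$, let $F^\lambda R_j$ be the limit of
$F_{v_i}^\lambda R_j$ along this ultrafilter in the compact union of the Grassmannians of $R_j$.
The axioms of a filtration are closed conditions, so $F$ is a filtration.

A non-zero $\sigma\in F^\lambda R_j$ is a limit of sections $\sigma_i\in F^\lambda_{v_i}R_j$. By
(V1) and the lower semicontinuity of the log canonical threshold on $X\times\PP(R_j)$, see
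\cite{DK01}, we get
\begin{equation}\label{lctbound}
\lct_x(\sigma)\leq a/\lambda\qquad\text{for }\lambda>0\text{ and }0\neq\sigma\in F^\lambda R_j .
\end{equation}

\begin{claim}\label{volume}
If $0<\lambda'<\lambda$, then $V_F(\lambda')\geq V_\infty(\lambda)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{volume}]
We may assume that $V_\infty(\lambda)>0$, and then that $V_{v_i}(\lambda)>0$ for all $i$. Choose
$H$ very ample such that $G:=K_X+(n+2)H$ is very ample. As $M$ is big, there are $c\in\NN$ and a
non-zero $\tau\in H^0(X,cM-G)$. Fix $j$ so large that $j\lambda-A(v_i)\geq(j+c)\lambda'$ for all
$i$, and put
\[
\JJ_i:=\JJ\big(\bb_\bullet(F_{v_i},\lambda)^j\big),\qquad
W_i:=H^0\big(X,\mathcal O_X(jM+G)\otimes\JJ_i\big).
\]
By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal O_X(jM+G-H)\otimes\JJ_i$ is
globally generated. Hence $W_i$ has base ideal $\JJ_i$ and maps $X$ birationally onto its image.
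Let $d_i$ be the degree of this image, and let $B_i$ be the divisor defined by $\JJ_i$ on a log
resolution. By subadditivity, the sections in $F_{v_i}^{jl\lambda}R_{jl}$ vanish on $\JJ_i^l$ for
all $l$. Thus
\[
(jM+G)^n\geq d_i=\vol(jM+G-B_i)\geq\vol(jM-B_i)\geq j^nV_{v_i}(\lambda).
\]
So $d_i$ takes a constant value $d\geq j^nV_\infty(\lambda)$ on a set of indices in the
ultrafilter. For these indices, a birational projection of the image onto a hypersurface of degree
$d$ shows that
\[
\dim W_i^l\geq d\binom{l-d+n}{n}\qquad\text{for all }l\geq d,
\]
where $W_i^l$ is the span of the products of $l$ elements of $W_i$. By (V2) and the choice of $j$,
the space $\tau^lW_i^l$ is contained in $F_{v_i}^{l(j+c)\lambda'}R_{l(j+c)}$. Passing to the limit
first in $i$ and then in $l$, we obtain
\[
V_F(\lambda')\geq\frac d{(j+c)^n}\geq\Big(\frac j{j+c}\Big)^nV_\infty(\lambda).
\]
It remains to let $j\to\infty$.
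\end{proof}

The claim gives $V_F\geq V_\infty$ almost everywhere, so $\ee^aP(F)\leq\lim\Theta(v_i)$. If Lemma
\ref{support}(1) applies, we take $v=0$. Otherwise $\bb_\bullet(F,a)\neq0$, and $a>0$ by
\eqref{lctbound}. For $j$ large and divisible, $\JJ(\bb_\bullet(F,a))$ is the multiplier ideal of
$\frac1j\operatorname{div}(\sigma)$ for a general $\sigma\in F^{ja}R_j$. It vanishes at $x$ by
\eqref{lctbound}. Now (V3) and Lemma \ref{support}(2) provide the required valuation.
\end{proof}

\section{Centres of Minimizers and Adjoint Systems}\label{sec4}

From now on $M=\sum m_iL_i$ satisfies the hypotheses of Theorem \ref{thmA}. We write
$\nu_i:=\nu(L_i)$.

\begin{proposition}\label{descent}
Let $v$ be a valuation whose centre $Z$ meets $U$ and has positive dimension. Then
$\theta(x')<\Theta(v)$ for all $x'$ in a dense Zariski open subset of $Z\cap U$.
\end{proposition}

\begin{proof}
We distinguish two cases. In the \emph{first case} some $L_i$ satisfying $(b)$ is not numerically
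trivial on $Z$. We let $f\colon X\to T$ be the corresponding morphism. In the \emph{second case}
there is no such index, and we let $f$ be the identity. In both cases $k:=\dim f(Z)\geq1$. A
general point $x'\in Z\cap U$ is the image of a point $p$ as in Subsection \ref{bodies}, and we use
the bodies defined there.

Let $\EE$ denote the average over $\Delta(M)$ with weight $\ee^{-w\cdot\alpha}$. Let
$Q\subset\RR^k_{\geq0}$ be the slice of $\Delta(M)$ over $(\alpha,\gamma)$, and define
$\rho=\rho(\alpha,\gamma)$ by $\vol(Q)=\rho^k/k!$. The function $\rho$ is positive almost
everywhere on $\Delta(M)$.

\begin{claim}\label{width}
$\EE(\rho)>k+1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{width}]
In the first case $L_i=f^*N$ with $N$ ample, so $N^k\cdot f(Z)\geq1$. Let $0<t<m_i$ be rational.
Lemma \ref{translate}, applied to $D=M-tL_i$, and the Brunn--Minkowski inequality show that the
slice of $\Delta(M-tL_i)$ over $(\alpha,\gamma)$ has volume at most $(\rho-t)_+^k/k!$. Together
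with \eqref{integral} and Proposition \ref{growth}, this gives
\[
\EE\big((1-t/\rho)_+^k\big)\geq\frac{P(v;M-tL_i)}{P(v;M)}\geq(1-t/m_i)^{\nu_i}.
\]
Integrating in $t$, we find $\EE(\rho)/(k+1)\geq m_i/(\nu_i+1)>1$.

In the second case $k=\dim Z$. Since $M^k\cdot Z>0$, there are integers $k_i\geq0$ with sum $k$
such that $L_1^{k_1}\cdots L_s^{k_s}\cdot Z\geq1$. Every index with $k_i>0$ satisfies $(a)$. Put
\[
N:=\sum_ik_iL_i,\qquad b:=(N^k\cdot Z)^{1/k}.
\]
Keeping a single term of the multinomial expansion, we get
$b^k\geq k!\prod_ik_i^{k_i}/k_i!\geq k!$. Let $t>0$ be rational. By Lemma \ref{translate} and the
Brunn--Minkowski inequality, the slice of $\Delta(M+tN)$ has volume at least $(\rho+tb)^k/k!$
wherever $Q\neq\emptyset$. On the other hand, we can apply Proposition \ref{growth} to one $L_i$
at a time. Hence
\[
1+tkb\,\EE(1/\rho)\leq\EE\big((1+tb/\rho)^k\big)\leq\frac{P(v;M+tN)}{P(v;M)}
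\leq\prod_i\Big(1+\frac{tk_i}{m_i}\Big)^{\nu_i}\leq\exp\Big(\frac{tk}{\ee}\Big).
\]
Letting $t\to0$ gives $b\,\EE(1/\rho)\leq1/\ee$. By Jensen's inequality,
$\EE(\rho)\geq\ee\,b\geq\ee\,(k!)^{1/k}$. This exceeds $k+1$, because
$(k+1)^k/k!=\prod_{j=1}^k(1+1/j)^j<\ee^k$.
\end{proof}

Among the subsets of $\RR^k_{\geq0}$ of volume $\rho^k/k!$, the simplex $\{|\beta|\leq\rho\}$ has
the smallest mean value of $|\beta|$, namely $k\rho/(k+1)$. The claim therefore yields
$\EE(|\beta|)>k$.

Choose finitely many non-zero sections $\sigma_l\in R_{j_l}$ with $j_l\geq1$ such that the vectors
$(j_l,\init(\sigma_l))$ generate $\ZZ^{n+1}$, and let $\Pi\subset\Delta(M)$ be the convex hull of
the points $\init(\sigma_l)/j_l$. If we take enough sections, then
\begin{equation}\label{moment}
\EE(|\beta|\,\mathbf 1_\Pi)>k .
\end{equation}
For $\eta>0$, let $v_\eta$ be the valuation which is monomial at $p$ with weights $w_i$ on the
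$y_i$, weight $\eta$ on each $u_i$ and weight $0$ on each $z_i$. Its centre contains $x'$, and
\[
v_\eta\geq v,\qquad A(v_\eta)=A(v)+k\eta .
\]
The values of $w\cdot\alpha$ on $\NN^r$ form a discrete set. So for small $\eta$ each $\sigma_l$,
and hence each product $\sigma$ of them, satisfies $v_\eta(\sigma)=w\cdot\alpha+\eta|\beta|$, where
$\init(\sigma)=(\alpha,\beta,\gamma)$. Thus the initial exponents of $F_{v_\eta}^{j\lambda}R_j$
include all those of $R_j$ with $w\cdot\alpha\geq j\lambda$, and all those of the products of
degree $j$ with $w\cdot\alpha<j\lambda\leq w\cdot\alpha+\eta|\beta|$. We count the two sets by
equidistribution on $\Delta(M)$ and on $\Pi$, and obtain
\[
\Theta(v_\eta)\leq\ee^{A(v)+k\eta}\,n!\int_{\Delta(M)}\ee^{-w\cdot\alpha-\eta|\beta|\mathbf 1_\Pi}
=\Theta(v)\cdot\EE\big(\ee^{\eta(k-|\beta|\mathbf 1_\Pi)}\big).
\]
By \eqref{moment} the last factor is smaller than $1$ for small $\eta>0$.
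\end{proof}

\begin{corollary}\label{point}
Every minimizer at a point $x\in U$ has centre $\{x\}$.
\end{corollary}

\begin{proof}
Suppose that the centre $Z$ of a minimizer has positive dimension. The data $X$, $M$ and $Z$ are
defined over a countable algebraically closed field $\Bbbk\subset\CC$. The group
$\Aut(\CC/\Bbbk)$ acts on the scheme $X$. It preserves $M$, quasi-monomial valuations, log
discrepancies and dimensions of spaces of sections, hence also the function $\theta$. It is
transitive on the closed points of $Z$ which are generic over $\Bbbk$, so $\theta$ takes a single
value $\theta_0$ on them. These points are the complement of countably many proper subvarieties of
$Z$. Proposition \ref{descent} therefore gives $\theta_0<\theta(x)$. But they also accumulate at
$x$, so Proposition \ref{compact} gives $\theta(x)\leq\theta_0$, a contradiction.
\end{proof}

We can now prove Theorem \ref{thmA} in a more precise form, which is needed in Section \ref{sec5}.

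\begin{theorem}\label{main}
Let $M$ be as in Theorem \ref{thmA} and let $x\notin\mathbf B_+(M)$. Then there is an effective
$\QQ$-divisor $B\sim_\QQ cM$ with $0<c<1$ such that $x$ is an isolated point of the non-klt locus
of $(X,B)$. In particular, $x$ is not a base point of $K_X+M$.
\end{theorem}

\begin{proof}
Let $v$ be a minimizer at $x$, which exists by Proposition \ref{compact}. By Corollary
\ref{point} it is non-trivial. Put $a:=A(v)>0$ and $F:=F_v$, so that $\ee^aP(F)=\theta(x)$.

The trivial valuation is not a minimizer, so the hypothesis of Lemma \ref{support}(1) fails. Hence
there is an effective $B_1\sim_\QQ M$ with $v(B_1)>a$, and $\bb_\bullet(F,a)\neq0$. Suppose that
$\JJ(\bb_\bullet(F,a))$ vanishes along a positive-dimensional subvariety through $x$. Then (V3) and
Lemma \ref{support}(2) give a minimizer at $x$ whose centre contains this subvariety, contradicting
Corollary \ref{point}. So, for $j$ large and divisible and $\sigma\in F^{ja}R_j$ general, the
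divisor $B_0:=\frac1j\operatorname{div}(\sigma)\sim_\QQ M$ is klt on a punctured neighbourhood of
$x$. It satisfies $v(B_0)\geq a$.

For a small rational $\varepsilon>0$ put
\[
B:=(1-\varepsilon)B_0+(\varepsilon-\varepsilon^2)B_1\sim_\QQ(1-\varepsilon^2)M .
\]
On a log resolution of $B_0+B_1$ one sees that $B$ is still klt on the punctured neighbourhood.
Moreover $v(B)\geq a=A(v)$, so $B$ is not klt at $x$ by (V1). Finally, $M-B$ is nef and big, and
Nadel vanishing gives $H^1(X,\mathcal O_X(K_X+M)\otimes\JJ(B))=0$. As $x$ is an isolated point of
the zero scheme of $\JJ(B)$, some section of $K_X+M$ does not vanish at $x$.
\end{proof}

\section{Poincar\'e Series and Pluricanonical Maps}\label{sec5}

\subsection{An Embedding Criterion}
Let $\Omega\subset\CC^n$ be a bounded pseudoconvex domain, let $\Gamma$ be a group of automorphisms
acting freely and properly discontinuously, and put $Y:=\Gamma\backslash\Omega$. We use the same
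symbol for a line bundle on $Y$ and for its pullback to $\Omega$.

\begin{definition}
A line bundle $M$ on $Y$ with a smooth metric $h$ of positive curvature is \emph{isolating} if for
every $y\in Y$ there are integers $0<l<j$ and a non-zero $\tau\in H^0(Y,lM)$ such that $|\tau|_h$ is
bounded and $y$ is an isolated point of the non-klt locus of $\frac1j\operatorname{div}(\tau)$.
\end{definition}

The proof below averages products of two $L^2$ sections, a device of Gromov and Koll\'ar, see
\cite{Kol95}.

\begin{proposition}\label{poincare}
If $M$ and $M'$ are isolating, then the integrable holomorphic sections of $2K_Y+M+M'$ have no
common zero, and they separate the points and the tangent vectors of $Y$.
\end{proposition}

\begin{proof}
We first construct, for every $x\in\Omega$, an $L^2$ holomorphic section $\sigma_x$ of $K_\Omega+M$
which is non-zero at $x$ and vanishes at all other points of $\Gamma x$. Take $\tau$, $l$ and $j$
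for the image of $x$ in $Y$. The singular metric $\tilde h:=h\,|\tau|_h^{-2/j}$ has curvature at
least $1-l/j$ times that of $h$, and it dominates a positive multiple of $h$. Let $\chi$ be a smooth
section of $K_\Omega+M$ which is holomorphic and non-zero near $x$. Choose its compact support so
small that it contains no other non-klt point. Then $\bar\partial\chi$ is $L^2$ for $\tilde h$. By
the H\"ormander--Demailly estimate \cite[Chapter 5]{Dem12} there is a section $\psi$, which is $L^2$
for $\tilde h$, with $\bar\partial\psi=\bar\partial\chi$. Near each point of $\Gamma x$ the section
$\psi$ is holomorphic and $\tilde h$ is not integrable, so $\psi$ vanishes on $\Gamma x$. We take
$\sigma_x:=\chi-\psi$, and we define $\sigma'_x$ for $M'$ in the same way.

Let $g$ be an affine function on $\CC^n$. It is bounded on $\Omega$, so $g\,\sigma_y\sigma'_x$ is
integrable for all $x,y\in\Omega$. Its Poincar\'e series
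\[
\mathcal P(g\,\sigma_y\sigma'_x):=\sum_{\gamma\in\Gamma}\gamma^*(g\,\sigma_y\sigma'_x)
\]
converges locally uniformly to an integrable section of $2K_Y+M+M'$.

The product $\sigma_x\sigma'_x$ vanishes to order two on $\Gamma x\setminus\{x\}$. Hence
$\mathcal P(g\,\sigma_x\sigma'_x)$ has the same $1$-jet at $x$ as $g\,\sigma_x\sigma'_x$. As $g$
varies, we obtain all $1$-jets.

Now let $x$ and $y$ lie in different orbits. There are no base points, so it is enough to find a
section vanishing at exactly one of them. If $\sigma_y$ vanishes on $\Gamma x$, then
$\mathcal P(\sigma_y\sigma'_y)$ vanishes at $x$ and not at $y$. Otherwise we may choose $x$ in its
orbit such that $\sigma_y(x)\neq0$. Take $g$ with $g(y)=0\neq g(x)$. Then $g\,\sigma_y\sigma'_x$
vanishes on $\Gamma y$ and on $\Gamma x\setminus\{x\}$, but not at $x$. So its Poincar\'e series
vanishes at $y$ and not at $x$.
\end{proof}

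\subsection{Compact Quotients}

\begin{theorem}\label{holonomy}
Let $X$, $\nu$ and $m_0=1+\lceil\ee\nu\rceil$ be as in Theorem \ref{thmB}. Then $mK_X$ is base-point
free for $m\geq m_0$. If the universal cover of $X$ is a bounded domain, then $mK_X$ is very ample
for $m\geq2m_0$.
\end{theorem}

\begin{proof}
Let $\omega$ be the K\"ahler--Einstein form, with $\operatorname{Ric}\omega=-\omega$. Write
$T_X=\bigoplus T_i$ as an orthogonal sum of parallel subbundles of rank at most $\nu$. By de Rham's
theorem the metric is locally a product along this decomposition, and each factor is Einstein with
the same constant. So $L_i:=\det T_i^\vee$ has as its curvature the component of $\omega$ along
$T_i$, which is semipositive of rank at most $\nu$. Thus $L_i$ is nef, $\nu(L_i)\leq\nu$ and
$K_X=\sum L_i$. For $m\geq m_0$, Theorem \ref{main} applies to $M=(m-1)K_X$ at every point. This
proves the first assertion.

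A bounded domain with a compact quotient is pseudoconvex, by a theorem of Siegel \cite{Sie50}. Since
$X$ is compact, Theorem \ref{main} also says that $(m-1)K_X$ is isolating for $m\geq m_0$. For
$m\geq2m_0$ we apply Proposition \ref{poincare} to $M=(m_0-1)K_X$ and $M'=(m-m_0-1)K_X$.
\end{proof}

\begin{corollary}\label{polydisc}
Let $\Gamma\subset\PSL_2(\RR)^n$ be a torsion-free cocompact lattice and $X=\Gamma\backslash\HH^n$.
Then $mK_X$ is base-point free for $m\geq4$ and very ample for $m\geq8$. If $\Gamma$ lifts to
$\SL_2(\RR)^n$, then $mK_X$ is base-point free for $m\geq3$ and very ample for $m\geq5$.
\end{corollary}

\begin{proof}
The K\"ahler--Einstein metric is the product of the Poincar\'e metrics, and $\Gamma$ preserves each
factor. So $\nu=1$ and $m_0=4$ in Theorem \ref{holonomy}.

If $\Gamma$ lifts, the automorphy factor $c_iz_i+d_i$ defines a line bundle $L_i$ on $X$. Its
invariant metric has semipositive curvature of rank one, and $K_X=2\sum L_i$. By Theorem \ref{main},
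the bundle $\kappa\sum L_i=K_X+(\kappa-2)\sum L_i$ is base-point free for $\kappa\geq5$. By
Proposition \ref{poincare} it is very ample for $\kappa\geq10$. Take $\kappa=2m$.
\end{proof}

\begin{remark}\label{mixed}
Let $X=\Gamma\backslash(\Omega_1\times\dots\times\Omega_s)$ be a compact free quotient, where the
$\Omega_i$ are bounded symmetric domains and $\Gamma\subset\prod\Aut(\Omega_i)$. Then Theorem
\ref{holonomy} applies with $\nu\leq\max\dim\Omega_i$, however many factors there are. For a polydisc
quotient of mixed type, $\nu$ is at most the length of the longest orbit of $\Gamma$ on the set of
factors.
\end{remark}

\subsection{Hilbert Modular Varieties}

\begin{theorem}\label{hilbert}
Let $F$ be totally real of degree $n\geq2$, let $\Gamma\subset\SL_2(F)$ be a neat arithmetic
subgroup and put $Y:=\Gamma\backslash\HH^n$. The cusp forms of weight $(\kappa_1,\dots,\kappa_n)$
have no common zero on $Y$ if all $\kappa_i\geq5$. They separate the points and the tangent vectors
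of $Y$ if all $\kappa_i\geq10$.
\end{theorem}

\begin{proof}
Let $X$ be a smooth projective toroidal compactification of $Y$ with normal crossing boundary
$\partial$. Let $L_i$ be the canonical extension of the automorphic line bundle with factor
$c_iz_i+d_i$. We use the following results of Mumford \cite[Theorems 1.4 and 3.1, Proposition
3.4]{Mum77}. We have $K_X+\partial=2\sum L_i$, and this bundle is the pullback of an ample bundle on
the Baily--Borel compactification. The norm of a local frame of $L_i$ in the invariant metric, and
its inverse, grow at most like powers of logarithms along $\partial$. Finally, the Chern forms of
the invariant metrics represent the Chern classes of direct sums of the $L_i$.

The curvature of $L_i$ on $Y$ is semipositive of rank one. By the growth condition it extends to a
positive current in $c_1(L_i)$ with vanishing Lelong numbers, so $L_i$ is nef \cite{Dem12}. Moreover
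$c_1(L_i)^2=c_2(L_i\oplus L_i)=0$ in real cohomology, so $\nu(L_i)\leq1$.

If all $\kappa_i\geq5$, then $M:=\sum(\kappa_i-2)L_i$ satisfies the hypotheses of Theorem
\ref{main}, and $\mathbf B_+(M)\subset\partial$. The sections of
$K_X+M=\sum\kappa_iL_i-\partial$ are cusp forms. This proves the first assertion.

Since $M$ is big, it is $\QQ$-linearly equivalent to an effective divisor whose support contains
$\partial$. Add a small multiple of this divisor to the divisor $B$ of Theorem \ref{main}. The
conclusion of that theorem is preserved, and the section defining a multiple of $B$ now vanishes on
$\partial$, so its invariant norm is bounded. Thus $M|_Y$ is isolating. A weight with all entries at
least $10$ is a sum of two weights with all entries at least $5$. The second assertion therefore
follows from Proposition \ref{poincare}, because an integrable Hilbert modular form of such a weight
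has vanishing constant terms at all cusps.
\end{proof}

\begin{thebibliography}{AFG25}

\bibitem[AFG25]{AFG25} M.~Alessandro, D.~Frapporti and C.~Glei\ss ner, \emph{Pluricanonical geometry
of varieties isogenous to a product and abelian covers}, arXiv:2512.21294.

\bibitem[AS95]{AS95} U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for
adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv.
Math. \textbf{365} (2020), 107062.

\bibitem[Bom73]{Bom73} E.~Bombieri, \emph{Canonical models of surfaces of general type}, Publ. Math.
IH\'ES \textbf{42} (1973), 171--219.

\bibitem[Bou14]{Bou14} S.~Boucksom, \emph{Corps d'Okounkov}, S\'eminaire Bourbaki, Ast\'erisque
\textbf{361} (2014), 1--41.

\bibitem[Cat00]{Cat00} F.~Catanese, \emph{Fibred surfaces, varieties isogenous to a product and
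related moduli spaces}, Amer. J. Math. \textbf{122} (2000), 1--44.

\bibitem[Dem12]{Dem12} J.-P.~Demailly, \emph{Analytic methods in algebraic geometry}, International
Press, 2012.

\bibitem[DK01]{DK01} J.-P.~Demailly and J.~Koll\'ar, \emph{Semi-continuity of complex singularity
exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{34} (2001), 525--556.

\bibitem[Han26]{Han26} Jingjun Han, \emph{A linear bound for Fujita's freeness conjecture},
arXiv:2609.01574.

\bibitem[HL24]{HL24} Jiyuan Han and C.~Li, \emph{Algebraic uniqueness of K\"ahler--Ricci flow limits
and optimal degenerations of Fano varieties}, Geom. Topol. \textbf{28} (2024), 539--592.

\bibitem[HT00]{HT00} J.-M.~Hwang and W.-K.~To, \emph{On Seshadri constants of canonical bundles of
compact quotients of bounded symmetric domains}, J. Reine Angew. Math. \textbf{523} (2000),
173--197.

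\bibitem[JM12]{JM12} M.~Jonsson and M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for
sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

\bibitem[KK12]{KK12} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of
integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012),
925--978.

\bibitem[Kol95]{Kol95} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton
University Press, 1995.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Mum77]{Mum77} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact
case}, Invent. Math. \textbf{42} (1977), 239--272.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Fujita's freeness conjecture}, preprint, 23 September 2026,
\url{https://github.com/openai/math}.

\bibitem[Sie50]{Sie50} C.~L.~Siegel, \emph{Analytic functions of several complex variables},
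Institute for Advanced Study, Princeton, 1950.

\bibitem[Wu15]{Wu15} J.~Wu, \emph{Poincar\'e series and very ampleness criterion for pluri-canonical
bundles}, arXiv:1504.00081.

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math.
\textbf{191} (2020), 1003--1030.

\bibitem[Yeu00]{Yeu00} S.-K.~Yeung, \emph{Very ampleness of line bundles and canonical embedding of
coverings of manifolds}, Compositio Math. \textbf{123} (2000), 209--223.

\end{thebibliography}

\end{document}
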